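# Ordinary random quantum circuits are unitary designs at logarithmic depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that circuits of independent Haar-random two-qubit gates form relative-error unitary $t$-designs at logarithmic depth, with no engineered block structure. For the standard brickwork circuit on $n$ qubits, in any fixed dimension, depth $O(\log(n/\varepsilon)+t\log^2 2t)$ suffices. For an arbitrary layout, it suffices that the gates connect all the qubits $O(t\log 2t\,\log n+\log(1/\varepsilon))$ times in succession. For fixed $t$, the all-to-all circuit needs $O(n\log n)$ gates. The dependence on $n$ is optimal. We also obtain an absolute spectral gap for every connected layout, and prove the anticoncentration conjecture of Dalzell, Hunter-Jones and Brandão for all deterministic layouts.

## 1. Introduction

For a random $n$-qubit unitary $U$, let $\Phi(f)=\mathbb E\,U^{\otimes t}f\,U^{\dagger\otimes t}$. Let $P$ be the same map for Haar measure. We call $U$ an **$(\varepsilon,t)$-design** if

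$$(1+\varepsilon)P-\Phi\quad\text{and}\quad \Phi-(1-\varepsilon)P$$

are completely positive. This is the relative-error definition. It implies diamond-norm ("additive") error at most $2\varepsilon$. For $t\ge2$ it also implies *anticoncentration*: the collision probability $Z=\mathbb E\sum_x|\langle x|U|0\rangle|^4$ is at most $1+\varepsilon$ times its Haar value.

Specially structured circuits form designs at depth $O(\log n)$ [2, 3]. Those papers left open whether ordinary random circuits do. This does not follow by adding gates, because extra random gates can slow convergence [4].

### Previous results

- **Ordinary circuits, relative error.** Following [5, 6], Baer and Haah [7] proved a constant spectral gap for one-dimensional brickwork, giving depth $O(nt+\log(1/\varepsilon))$. The known bound for all-to-all circuits is $O(n^2)$ gates for fixed $t$.
- **Ordinary circuits, additive error.** LaRacuente [8] obtained depth $O(5^{\log^*n}\,t\log t\,\log(nt/\varepsilon))$ for one-dimensional brickwork, with related bounds for randomly placed gates. These bounds do not give relative error or anticoncentration.
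- **Structured circuits.** Schuster, Haferkamp and Huang [2] obtained depth $O(t\,\mathrm{polylog}(t)\log(n/\varepsilon))$; see also LaRacuente and Leditzky [3]. Liu and Helsen [9] constructed designs of depth $O(\log(n/\varepsilon)+t\log t)$ for $t=O(n)$.
- **General layouts.** Belkin et al. [10] proved bounds that are linear in $n$ and exponential in the depth needed to connect the qubits. Mittal and Hunter-Jones [11] treated gates sampled from graphs. Belkin, Allen and Clark [12] conjectured that the complete graph needs $\Theta(n\log n)$ gates and that $O(\log n)$ connections suffice on every graph.
- **Anticoncentration.** Here $\Theta(n\log n)$ gates are necessary and sufficient in one dimension and on the complete graph [13, 14]. This yields state 2-designs [15]. Dalzell, Hunter-Jones and Brandão [14, Conjecture 1] conjectured the same bound for all regularly connected layouts, in which every cut is crossed once in every $O(n)$ gates.

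### New results

A **round** $G$ is a finite ordered list of pairs of qubits. Each pair receives an independent Haar-random gate. The round is **connected** if its pairs form a connected graph on $[n]$. Its length and depth are unrestricted.

For a partition $\pi$ of $[n]$ into $|\pi|$ blocks, let $\partial_G\pi$ be the number of blocks that some pair of $G$ joins to another block. A random round, taking finitely many values, is **$\alpha$-isoperimetric** if

$$\mathbb E\,e^{-\partial_G\pi}\le e^{-\alpha|\pi|}\qquad\text{whenever }|\pi|\ge2. \tag{1}$$

Every connected round is $1$-isoperimetric. Throughout, $n\ge2$, $t\ge1$, $0<\varepsilon<1$ and $0<\alpha\le1$. Put

$$T_*=t\log(2t)\log n+\log(1/\varepsilon).$$

**Theorem 1.** There is an absolute constant $C$ such that any circuit of at least $CT_*/\alpha$ independent $\alpha$-isoperimetric rounds is an $(\varepsilon,t)$-design.

**Theorem 2.** Let $G$ be a connected round made of $\ell$ layers, each consisting of disjoint pairs. Suppose that every ball of radius $r$ in its graph has at most $(2r+1)^d$ vertices. Then repeating the layout $G$ at least

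$$C_{\ell,d}\big(\log(n/\varepsilon)+t\log^2(2t)\big)$$

times gives an $(\varepsilon,t)$-design.

Theorem 2 covers brickwork in every fixed dimension, with open or periodic boundaries.

**Corollary 3.** The following hold with absolute implied constants.

1. Any $O(T_*)$ connected rounds, with a large enough implied constant, give an $(\varepsilon,t)$-design.
2. Suppose pairs are drawn independently from a distribution under which every cut is crossed with probability at least $\kappa>0$. Then $O(T_*/\kappa)$ gates suffice. This is $O(nT_*)$ for the complete graph and $O(mT_*)$ for any connected graph with $m$ edges.
3. For even $n$, $O(T_*)$ layers of independent uniform perfect matchings suffice.
4. The moment map $\Phi_G$ of every connected round satisfies $\|\Phi_G-P\|_{2\to2}\le1-\Omega(1)$, uniformly in $n$, $t$ and $G$.
5. On qudits of any dimension $q\ge2$, $O(\log q\log n+\log(1/\varepsilon))$ connected rounds give an $(\varepsilon,2)$-design.

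Part 2 proves the growth rates conjectured in [12]. Part 5 proves the conjecture of [14] for deterministic layouts, with the stronger conclusion of a 2-design. For $t\ge2$, every layout needs $\Omega(n\log n)$ gates and depth $\Omega(\log n)$ [14]. So the dependence on $n$ is optimal for brickwork, the complete graph and random matchings.

### Method

The plan resembles the analysis of sparse hashing by Meel ⓡ Akshay [1]. A sparse hash has a poor worst-case collision probability. They replace the worst-case bound by an isoperimetric estimate that depends on the scale, and their algorithm stops at a suitably chosen prefix of the hash.

We treat a shallow circuit as a sparse hash. The worst-case bound is now the spectral gap, which loses a factor $e^{\Theta(nt)}$. We instead bound the collision sum $\|\Phi f\|_2^2$ by a random partition of the qubits, at a cost of $(2t)^{2t}$ per block. Inequality (1) makes the number of blocks fall at a rate proportional to itself. We then stop at a prefix where the accumulated decay pays for the remaining blocks.

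Projections onto clusters of qubits appear in [10]. The new ingredient here is a random process in which clusters both merge and split.

## 2. Estimates for two blocks

Give the operators on $(\mathbb C^{2^n})^{\otimes t}$ the inner product $\langle f,g\rangle=\tau(f^\dagger g)$, where $\tau$ is the normalized trace. For maps on this Hilbert space, $\|\cdot\|$ is the operator norm and $\le$ is the positive-semidefinite order, not the completely positive order.

The map $\rho(U)f=U^{\otimes t}fU^{\dagger\otimes t}$ is a unitary representation that ignores phases. For $A\subseteq[n]$, let $P_A$ be its Haar average over unitaries on $A$. This is an orthogonal projection, and $P=P_{[n]}$. Projections on disjoint sets commute, and $P_AP_B=P_B$ if $A\subseteq B$.

A list $G=(e_1,\dots,e_s)$ has moment map $\Phi_G=P_{e_1}\cdots P_{e_s}$. We index gates in this multiplication order. All our hypotheses are invariant under reversing it.

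We use one external theorem about circuits.

**Fact** (Baer and Haah [7], main theorem, part 3). Let $\Theta$ be the moment map of the two layers of brickwork on a line $A$ of at least two qubits, with open boundaries. For every $t$,

$$\|\Theta-P_A\|\le1-\gamma,\qquad \gamma=2^{-53}.$$

Dong and Fan [16] improve the constant. If constants may depend on $t$, the older gap of [5] can be used throughout instead.

For disjoint sets $A\ni a$ and $B\ni b$, define

$$\lambda(A,B)=\|P_AP_BP_{\{a,b\}}P_AP_B-P_{A\cup B}\|.$$

This depends only on $|A|$, $|B|$ and $t$.

**Lemma 4.** (a) $\lambda(A,B)\le1-\gamma$.

(b) For disjoint $X,Y,Z$,

$$\|P_{X\cup Y}P_{Y\cup Z}-P_{X\cup Y\cup Z}\|\le(1-\gamma)^{\lfloor|Y|/2\rfloor}.$$

*Proof.* (a) Arrange $A$ and then $B$ on a line, with $a$ adjacent to $b$. In $P_AP_B\Theta P_AP_B$, every gate except $\{a,b\}$ is absorbed by an outer factor. Apply the Fact.

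(b) This is the standard light-cone argument; compare [17]. Arrange $X,Y,Z$ in order and put $j=\lfloor|Y|/2\rfloor$. In the $i$th layer from the right of $\Theta^j$, mark the gates contained in the first $|X|+i$ qubits.

An unmarked gate avoids $X$ and every marked gate to its right. So all unmarked gates can be moved to the right and absorbed by $P_{Y\cup Z}$. The marked gates lie in $X\cup Y$. Hence

$$P_{X\cup Y}\Theta^jP_{Y\cup Z}=P_{X\cup Y}P_{Y\cup Z}.$$

Finally, $\|\Theta^j-P_{X\cup Y\cup Z}\|\le(1-\gamma)^j$. ∎

When a large block meets a small one, we need a bound below $1/2$ that is uniform in $t$.

**Lemma 5.** For each fixed $m=|B|$,

$$\limsup_{|A|\to\infty}\ \sup_t\lambda(A,B)\le\tfrac{11}{24}.$$

*Proof.* Take any sequence of pairs $(A,t)$ with $|A|\to\infty$. Work in the C\*-algebra of bounded sequences of maps modulo sequences whose norms tend to zero. Its norm is the limit superior of the norms.

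Label the qubits of $A$ by $1,2,\dots$, with $a=1$. For a fixed unitary $g$ acting on $B$ and finitely many of these qubits, write $[g]=P_A\rho(g)P_A$. Three rules hold.

- **(i)** $[ugu']=[g]$ if $u$ and $u'$ act only on $A$.
- **(ii)** $[gh]=[g][h]$ if $g$ and $h$ use disjoint subsets $X$ and $Z$ of $A$.
- **(iii)** $[w]=P_{A\cup B'}$ if $w$ swaps $B'\subseteq B$ with a subset $X$ of $A$.

Rule (i) is immediate. For (ii), write

$$[gh]=P_A\rho(g)P_{A\setminus X}P_{A\setminus Z}\rho(h)P_A$$

and apply Lemma 4(b). This rule is a version of Ismagilov–Olshanski multiplicativity [18]. For (iii), apply Lemma 4(b) to $[w]=P_AP_{(A\setminus X)\cup B'}\rho(w)$.

*Step 1: controlled Paulis give commuting projections.* For a Hermitian Pauli string $\sigma$ on $B$, let $\sigma^{x_i}$ denote $\sigma$ controlled by qubit $i$. Put $C_\sigma=[\sigma^{x_i}]$. This is self-adjoint. By (i), it depends neither on $i$ nor on the phase of $\sigma$, so we regard $\sigma$ as an element of $\mathbb F_2^{2m}$.

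By (ii), $C_\sigma C_{\sigma'}=[\sigma^{x_1}\sigma'^{\,x_2}]$. Exchanging the two gates introduces at most a controlled-$Z$ on qubits $1,2$. So the $C_\sigma$ commute. Conjugating by the CNOT $x_1\mapsto x_1\oplus x_2$ gives

$$C_\sigma C_{\sigma\sigma'}=[\sigma^{x_1\oplus x_2}\sigma'^{\,x_2}]=C_\sigma C_{\sigma'}.$$

Since $C_I=P_A$, each $C_\sigma$ is a projection, and $C_\sigma C_{\sigma'}\le C_{\sigma\sigma'}$. The joint spectral decomposition therefore has the form

$$P_A=\sum_HQ_H,\qquad C_\sigma=\sum_{H\ni\sigma}Q_H,$$

where $H$ ranges over subgroups of $\mathbb F_2^{2m}$ and the $Q_H$ are mutually orthogonal projections.

*Step 2: the full subgroup.* Let $Q$ be the projection for $H=\mathbb F_2^{2m}$. We have $Q\rho(\sigma^{x_i})Q=Q$, so unitarity gives $\rho(\sigma^{x_i})Q=Q$. Unitaries on $A$ also fix $Q$.

A swap $w$ of $B$ with $m$ qubits of $A$ is a product of controlled Paulis and Hadamard gates on $A$. Thus $[w]Q=Q$, and (iii) gives $Q\le P_{A\cup B}$.

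*Step 3: averaging.* Let $F$ be the projection $P_AP_B-P_{A\cup B}$. It satisfies $FQ=0$ and absorbs unitaries on $A$ and unitaries on $B$.

The Clifford group of $B$ is transitive on nonidentity Paulis, and on ordered anticommuting pairs. A proper subgroup contains at most half of the nonidentity Paulis. It also lies in the set of Paulis commuting with some $\xi\ne I$. By double counting, that set contains a fraction $(4^{m-1}-1)/(4^m-1)\le1/4$ of the anticommuting pairs. Averaging over Clifford conjugates therefore gives

$$FC_{Z_b}F\le\tfrac12F,\qquad FC_{X_b}C_{Z_b}F\le\tfrac14F.$$

Put $D=P_{A\cup\{b\}}$. Since $C_{X_b}D=C_{Z_b}D=D$, we get $FDF\le\frac14F$.

*Step 4: a finite subgroup.* Let $s_{ij}$ and $z_{ij}$ denote swap and controlled-$Z$. By (iii), $[s_{1b}]=D$. The element $Y=[s_{1b}z_{1b}]$ is self-adjoint and satisfies $YD=DY=D$. The identity

$$s_{2b}z_{2b}\,s_{1b}z_{1b}=s_{1b}z_{2b}\,s_{12}z_{12}$$

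gives $Y^2=[s_{1b}z_{2b}]=DC_{Z_b}=D$. Hence $(Y-D)^2=0$, so $Y=D$.

The two CNOTs on $\{1,b\}$ generate a group of order six. Up to Hadamard gates on the left and right, its elements are the identity, $z_{1b}$ twice, $s_{1b}$ once, and $s_{1b}z_{1b}$ twice. The projection $P_{\{1,b\}}$ is at most the average of $\rho$ over this group. Therefore

$$FP_{\{1,b\}}F\le\tfrac16F(1+2C_{Z_b}+3D)F\le\tfrac{11}{24}F.$$

The norm of the left side is the limit superior of $\lambda(A,B)$ along our sequence. ∎

Put $b_0=\lceil3/\gamma\rceil$. By Lemma 5, fix an absolute integer $M\ge b_0$ such that $\lambda(A,B)\le0.46$ for all $t$ whenever $|A|>M$ and $|B|\le b_0$. Define

$$p(A,B)=\begin{cases}0.54&\text{if one size exceeds }M\text{ and the other is at most }b_0,\\ \gamma&\text{otherwise.}\end{cases}$$

In all cases, $\lambda(A,B)\le1-p(A,B)$.

## 3. A chain on partitions

Start from the partition into singletons and read the gates in order. A gate inside a block does nothing. A gate $\{a,b\}$ joining different blocks $A\ni a$ and $B\ni b$ causes a **move**:

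- with probability $p(A,B)$, *merge* the blocks into $A\cup B$;
- otherwise, *split* them into $A\setminus\{a\}$, $\{a,b\}$ and $B\setminus\{b\}$, discarding empty sets.

The one-block partition is absorbing. Define

$$P_\pi=\prod_{A\in\pi,\ |A|\ge2}P_A.$$

Initially $P_\pi$ is the identity, and at absorption it is $P$.

**Lemma 6.** If the gate $e$ takes $\pi$ to the random partition $\pi'$, then $P_eP_\pi P_e\le\mathbb E\,P_{\pi'}$.

*Proof.* Equality holds if $e$ lies inside a block. Otherwise put

$$F=P_AP_B,\qquad F'=P_{A\setminus\{a\}}P_eP_{B\setminus\{b\}},\qquad X=P_eF-P_{A\cup B}.$$

Then $\|X\|^2=\lambda(A,B)\le1-p$, where $p=p(A,B)$.

The projections $P_{A\setminus\{a\}}$ and $P_{B\setminus\{b\}}$ commute with $P_e$ and are absorbed by $F$. Hence $(F'-P_{A\cup B})X=X$, and so

$$P_eFP_e-P_{A\cup B}=XX^\dagger\le(1-p)(F'-P_{A\cup B}).$$

That is, $P_eFP_e\le pP_{A\cup B}+(1-p)F'$.

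Omitting singleton factors does not change the left side, because $P_e$ absorbs them. It can only increase the right side. Tensoring with the projections of the other blocks proves the claim. ∎

**Lemma 7.** There are an absolute constant $c\in(0,1)$ and a function $V$ on partitions with the following properties. It vanishes on the one-block partition, and otherwise

$$c|\pi|\le V(\pi)\le|\pi|.$$

If an $\alpha$-isoperimetric round takes a fixed $\pi$ to $\pi'$ using $N$ moves, then

$$\mathbb E\,e^{V(\pi')+cN}\le e^{(1-c\alpha)V(\pi)}. \tag{2}$$

*Proof.* Put $R=3/\gamma$ and $\eta=R^{-M-1}/100$. Define $W=W_0-\eta W_1$, where

$$W_0(\pi)=\sum_{A\in\pi}\min(|A|,M),\qquad W_1(\pi)=\sum_{A\in\pi}R^{\min(|A|,M+1)}.$$

Each block contributes between $0.99$ and $M$ to $W$. So a move changes $W$ by at most $3M$ in absolute value.

We claim that each move has $\mathbb E\,\Delta W\le-\eta$. Let the two block sizes be $x\ge y$. A split changes $W_0$ by $\mathbf 1_{x>M}+\mathbf 1_{y>M}$.

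- **Case $x>M$.** A merge lowers $W_0$ by $\min(y,M)$. If $y>b_0$, then $\mathbb E\,\Delta W_0\le-\gamma b_0+2\le-1$. If $y\le b_0$, then $\mathbb E\,\Delta W_0\le-0.54+0.46=-0.08$. Also $\Delta W_1\ge-2R^{M+1}$. Hence $\mathbb E\,\Delta W\le-0.06\le-\eta$.
- **Case $x\le M$.** Neither outcome increases $W_0$. Removing the two old blocks lowers $W_1$ by at most $2R^x$, and a merge creates a block of weight at least $R^{x+1}$. Hence $\mathbb E\,\Delta W_1\ge(\gamma R-2)R^x\ge1$.

This proves the claim.

Set $\theta=\eta/(18M^2)$ and $\beta=\theta\eta/2$. Since $e^u\le1+u+u^2$ for $|u|\le1$, each move satisfies

$$\mathbb E\,e^{\theta\Delta W}\le1-\theta\eta+9M^2\theta^2\le e^{-\beta}.$$

Iterating over the gates of any fixed round gives

$$\mathbb E\,e^{\theta(W(\pi')-W(\pi))+\beta N}\le1.$$

A block of $\pi$ stays intact until it takes part in a move. So every block counted by $\partial_G\pi$ takes part in some move, and

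$$2N\ge\partial_G\pi. \tag{3}$$

For $|\pi|\ge2$, apply Cauchy–Schwarz, then (3), then Jensen's inequality and (1):

$$\mathbb E\,e^{\theta(W(\pi')-W(\pi))/2+\beta N/4}\le\big(\mathbb E\,e^{-\beta N/2}\big)^{1/2}\le\big(\mathbb E\,e^{-\beta\partial_G\pi/4}\big)^{1/2}\le e^{-\alpha\beta|\pi|/8}.$$

Take $c=\beta/8$ and $V=\theta W/2$, except that $V=0$ on the one-block partition. The stated bounds on $V$ hold, and (2) follows. For $|\pi|=1$, (2) is trivial. ∎

## 4. Choosing the prefix

We need to control $e^{KV}$ with $K$ of order $t\log 2t$, whereas (2) controls only $e^V$. At a fixed time the larger moment may be huge, because of a late burst of splits. We therefore stop adaptively.

Let $\pi_r$ be the partition after $r$ rounds.

**Lemma 8.** Let $K,L\ge1$. There are a deterministic $T_0$ and a stopping time $r_*\le T_0$ such that

$$\mathbb E\big[\mathbf 1_{|\pi_{r_*}|\ge2}\,e^{KV(\pi_{r_*})}\big]\le e^{1-L}. \tag{4}$$

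For rounds as in Theorem 1, one can take $T_0=O(\alpha^{-1}(K\log n+L))$. For rounds as in Theorem 2, one can take $T_0=O_{\ell,d}(\log n+L+K\log2K)$.

*Proof.* Put $\delta=c\alpha$ and $r_0=\lceil\delta^{-1}\log n\rceil$. By (2) and Jensen's inequality,

$$\log\mathbb E\,e^{V(\pi_{r_0})}\le(1-\delta)^{r_0}n\le1.$$

Write $v_s=V(\pi_{r_0+s})$, and let $N_s$ be the number of moves in round $r_0+s$. Put

$$S_s=\sum_{i=0}^{s-1}(\delta v_i+cN_{i+1}).$$

By (2) and the independence of the rounds, $e^{v_s+S_s}$ is a supermartingale with initial mean at most $e$.

Let $r_*=r_0+s$, where $s\ge0$ is the first index at which

$$v_s=0\qquad\text{or}\qquad S_s\ge Kv_s+L.$$

If we stop with $v_s>0$, then $e^{Kv_s}\le e^{-L}e^{v_s+S_s}$. So optional stopping gives (4), once we show that $r_*$ is bounded.

If we have not stopped by index $s$, then

$$S_s-L<Kv_s,\qquad S_{s+1}\ge S_s+\delta\max\Big\{c,\frac{S_s-L}{K}\Big\}. \tag{5}$$

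In particular, once $S_s-L$ is positive, it grows by a factor of at least $1+\delta/K\ge e^{\delta/(2K)}$ per round.

*General rounds.* After $\lceil(K+L)/(c\delta)\rceil$ rounds without stopping, $S_s-L\ge K$. After another $\lceil2K\delta^{-1}\log n\rceil$ rounds, $S_s-L\ge Kn\ge Kv_s$, which forces us to stop.

*Periodic rounds of polynomial growth.* Here $\delta=c$. Assume that we do not stop at $s=0$, so that $m:=N_1\ge1$. Number the layers from the beginning of round $r_0+1$.

Suppose a move occurs at the pair $e$ in layer $j>\ell$. We claim that some move in layers $j-\ell,\dots,j-1$ occurs at a pair meeting $e$. Indeed, $e$ also appears in layer $j-\ell$. If it caused no move there, its endpoints were then in the same block. They can be separated only by a move at a pair containing one of them. This proves the claim.

Tracing backwards, every move in round $r_0+s+1$ is linked to one of the $m$ moves of round $r_0+1$ by fewer than $\ell(s+1)$ such links. Its endpoints therefore lie in one of $m$ fixed balls of radius $\ell(s+1)$. Each qubit meets at most $\ell$ gates per round. Together with (3), this gives, before stopping,

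$$v_s\le|\pi_{r_0+s}|\le2N_{s+1}\le m\ell\big(2\ell(s+1)+1\big)^d. \tag{6}$$

On the other hand, $S_1\ge cm$. Put $s_1=1+\lceil L/c^2\rceil$. If we have not stopped earlier, (5) gives $S_{s_1}-L\ge cm$. If we still have not stopped at some $s\ge2s_1$, then (5) and (6) give

$$cm\,e^{cs/(4K)}<Km\ell\big(2\ell(s+1)+1\big)^d.$$

The factor $m$ cancels. The remaining inequality fails for all $s\ge C'_{\ell,d}K\log2K$. This gives the second bound on $T_0$. ∎

## 5. Proof of Theorems 1 and 2

### Choi matrices

Call an operator $f$ a *density* if $f\ge0$ and $\tau(f)=1$. On two copies of a Hilbert space, let $\Omega$ be the density proportional to the maximally entangled state. Define $J(\Psi)=(\Psi\otimes1)\Omega$. Then $\tau(g\,\Psi(h))=\tau(J(\Psi)(g\otimes h^{\mathsf T}))$. Hence every density $g$ satisfies

$$|\langle g,\Psi g\rangle|\le\|J(\Psi)\|_\infty, \tag{7}$$

where $\|\cdot\|_\infty$ is the matrix operator norm.

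Consider the $t$-fold Haar twirl in dimension $k$, and write $(\mathbb C^k)^{\otimes t}=\bigoplus_\mu \mathcal V_\mu\otimes \mathcal S_\mu$ by Schur–Weyl duality. By Schur orthogonality and the hook formulas, the nonzero eigenvalues of its Choi matrix are

$$\frac{k^t\dim \mathcal S_\mu}{\dim \mathcal V_\mu}=t!\prod_{(i,j)\in\mu}\frac{k}{k+j-i}.$$

They are at least $1$, since $\dim\mathcal V_\mu\le k^t$. They are at most $t^{2t}$, since each row index satisfies $i\le\min(k,t)$ and $k/(k+1-i)\le i$.

The identity map on $t$ copies of one qubit has Choi norm $4^t$. Choi norms multiply under tensor products. So, with $\Lambda=(2t)^{2t}$,

$$\|J(P_\pi)\|_\infty\le\Lambda^{|\pi|}. \tag{8}$$

The support of $J(P)$ is the span of all the vectorized $U^{\otimes t}$, so it contains the support of $J(\Phi)$. Its nonzero eigenvalues are at least $1$. It is therefore enough to prove

$$\|J(\Phi-P)\|_\infty\le\varepsilon. \tag{9}$$

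### The collision bound

Apply Lemma 8 with $K=c^{-1}\log\Lambda$ and $L=1+\log(1/\varepsilon)$. Then $4T_0$ has the order required in the respective theorem.

Consider a stretch of at least $T_0$ rounds. Let $\Delta$ be its moment map minus $P$. Condition on its whole gate list $G=(e_1,\dots,e_s)$. Let $\pi(j)$ be the partition after $j$ gates, and put

$$\Psi_j=P_{e_{j+1}}\cdots P_{e_s},\qquad X_j=\Psi_j^\dagger P_{\pi(j)}\Psi_j.$$

Then $X_0=\Phi_G^\dagger\Phi_G$. By Lemma 6, $\langle f,X_jf\rangle$ is a submartingale for every $f$. Stop it at the end of round $r_*$, which is still a stopping time after conditioning on $G$. If the chain has been absorbed, the stopped value of $X_j$ is $P$. Subtracting $P$ gives

$$(\Phi_G-P)^\dagger(\Phi_G-P)\le\mathbb E\big[\mathbf 1_{|\pi_{r_*}|\ge2}\,\Psi^\dagger P_{\pi_{r_*}}\Psi\ \big|\ G\big],$$

where $\Psi$ is the product of the unread gates.

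Now average over $G$, using convexity of the squared norm. By (4) and the bound $\Lambda^{|\pi|}\le e^{KV(\pi)}$ for $|\pi|\ge2$, we obtain a finite sum

$$\Delta^\dagger\Delta\le\sum_\omega p_\omega\,\Psi_\omega^\dagger P_{\pi_\omega}\Psi_\omega,\qquad p_\omega\ge0,\qquad\sum_\omega p_\omega\Lambda^{|\pi_\omega|}\le\varepsilon. \tag{10}$$

Each $\Psi_\omega$ is completely positive and trace preserving. Reversing the gates shows that $\Delta^\dagger$ also satisfies a bound of the form (10).

Let $\Delta$ and $\Delta'$ be any two maps satisfying such bounds, and let $f$ be a density on the doubled space. Inequalities between positive operators can be tensored. Each $(\Psi_\omega\otimes\Psi'_{\omega'})f$ is a density. Thus (7) and (8) give

$$\|(\Delta\otimes\Delta')f\|_2^2\le\sum_{\omega,\omega'}p_\omega p'_{\omega'}\Lambda^{|\pi_\omega|+|\pi'_{\omega'}|}\le\varepsilon^2. \tag{11}$$

### From collisions to relative error

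Divide the circuit into four stretches of at least $T_0$ rounds each. They are independent, and $P$ absorbs every moment map. Hence

$$\Phi-P=\Delta_1\Delta_2\Delta_3\Delta_4.$$

Haar measure is invariant under transposition, so $(P_A\otimes1)\Omega=(1\otimes P_A)\Omega$. Moving projections across $\Omega$ one at a time gives

$$J(\Phi-P)=(\Delta_1\Delta_2\otimes\Delta_4^\dagger\Delta_3^\dagger)\,\Omega.$$

For every density $f$ on the doubled space, Cauchy–Schwarz and (11) yield

$$|\langle f,J(\Phi-P)\rangle|\le\|(\Delta_1^\dagger\otimes\Delta_4)f\|_2\,\|(\Delta_2\otimes\Delta_3^\dagger)\Omega\|_2\le\varepsilon^2.$$

Since $J(\Phi-P)$ is Hermitian, taking the supremum over $f$ proves (9), and hence both theorems. ∎

## 6. Proof of Corollary 3

**Part 1.** A connected round has $\partial_G\pi=|\pi|$ whenever $|\pi|\ge2$. Apply Theorem 1 with $\alpha=1$.

**Part 2.** Treat each gate as a round. For a partition with $k\ge2$ blocks, the gate joins two different blocks with probability at least $\kappa k/2$. Thus

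$$\mathbb E\,e^{-\partial_G\pi}\le1-(1-e^{-2})\kappa k/2\le e^{-\kappa k/3}.$$

Take $\alpha=\kappa/3$. The complete graph has $\kappa=2/n$, and a connected graph with $m$ edges has $\kappa\ge1/m$.

If $\kappa$ is the smallest cut probability, these circuits contain only $O(T_*)$ successive connected stretches in expectation, because each stretch must cross that cut. This is the connection count considered in [12].

**Part 3.** Fix a partition with $k\ge2$ blocks. At least $k-1$ blocks have size at most $n/2$. Reveal $\lceil k/8\rceil$ edges of the matching. Each time, reveal the partner of a vertex in such a block that no revealed edge has touched.

Fewer than $k/4$ vertices have been revealed before each choice, so a suitable block exists. The partner lies in the same block with conditional probability at most $(n/2-1)/(3n/4-1)\le2/3$. Otherwise a new block contributes to $\partial_G\pi$. Hence

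$$\mathbb E\,e^{-\partial_G\pi}\le\big(\tfrac23+\tfrac1{3e}\big)^{k/8}\le e^{-k/40}.$$

**Part 4.** Take $T_0$ rounds alternating between $G$ and its reversal. The resulting $\Delta$ has norm $\|\Phi_G-P\|^{T_0}$, and (10) gives $\|\Delta\|^2\le\varepsilon$. Here $T_0\le C(K\log n+1+\log(1/\varepsilon))$ with $C$ absolute. Letting $\varepsilon\to0$ with $n$ and $t$ fixed gives

$$\|\Phi_G-P\|\le e^{-1/(2C)}.$$

**Part 5.** For $t=2$ we can compute $\lambda$ directly, without the Fact. Let $\mathsf F_A$ swap the two copies of $A$. The range of $P_AP_B$ is spanned by $1,\mathsf F_A,\mathsf F_B,\mathsf F_{A\cup B}$. The range of $P_{A\cup B}$ is spanned by the first and last of these. Taking inner products with the identity and the swap gives

$$P_{\{a,b\}}\mathsf F_A=\frac q{q^2+1}\big(\mathsf F_{A\setminus\{a\}}+\mathsf F_{A\cup\{b\}}\big),$$

$$P_A\mathsf F_{A\setminus\{a\}}=u_A1+v_A\mathsf F_A,\qquad v_A=\frac{q^{2|A|-1}-q}{q^{2|A|}-1}\in[0,1/q],$$

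for some scalar $u_A$. Multiplying the corresponding identity for $B$ by $\mathsf F_B$ gives $P_B\mathsf F_{\{b\}}=v_B1+u_B\mathsf F_B$.

Modulo the range of $P_{A\cup B}$, the map $P_AP_BP_{\{a,b\}}$ therefore multiplies both $\mathsf F_A$ and $\mathsf F_B$ by $q(v_A+v_B)/(q^2+1)$. Hence

$$\lambda(A,B)\le\frac2{q^2+1}\le\frac25.$$

Run the chain with merge probability $3/5$. The weight $W(\pi)=|\pi|$ changes by at most $1$ per move and has drift at most $-1/5$. The rest of the proof of Lemma 7 applies with $M=1$ and $\eta=1/5$, and Lemma 8 is unchanged. Inequality (8) holds with $\Lambda=q^4$. Section 5 now gives the claim. ∎

In particular, if every window of $hn$ gates crosses every cut, then $O(hn\log q\log n)$ gates give $Z\le2Z_{\mathrm{Haar}}$.

## 7. Scope

For random layouts, some hypothesis like (1) is necessary. It is not enough that each cut is crossed with probability $1/2$ in each window of $O(n)$ gates. A layout could spend each window on one fixed pair with probability $1/2$. After $s$ gates, the value of $Z$ averaged over layouts is then at least $2^{-O(1+s/n)}$, so $\Omega(n^2)$ gates are needed.

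Our constants are very large, and we do not prove the exact constants or the extremality statements conjectured in [10, 12]. We leave open whether the factors of $\log t$ can be removed, and whether the additive dependence on $t$ and $\log n$ in Theorem 2 holds for every layout.
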